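\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\tx}{\tilde x}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Extreme events for arbitrary smooth interval maps]{Anomalous time-scaling of extreme events for arbitrary smooth interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the statistics of extreme events for every interval map with non-flat critical points and negative Schwarzian derivative whose attractor is a cycle of intervals. Nothing is assumed about critical orbits, invariant measures or rates of mixing. For almost every target, the Poincar\'e series at the target gives:
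\begin{itemize}
\item[i)] the almost sure growth of hitting times, maxima and Birkhoff sums of infinite observables;
\item[ii)] a necessary and sufficient condition in the dynamical Borel--Cantelli lemma;
\item[iii)] a closed asymptotic formula for the law of the hitting time.
\end{itemize}
This covers every quadratic map with no periodic or solenoidal attractor, including those whose invariant measure is infinite on every interval. The main step shows that, up to superpolynomially small probability, a typical target behaves as if the critical orbits stayed away from it, even when they are dense.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Infinite observables and infinite systems}
Let $f$ be an interval map, and write $x_t=f^t(x)$. Given a target $\tx$ and $\gamma>0$, put $\phi(x)=|x-\tx|^{-\gamma}$, $B_r=(\tx-r,\tx+r)$, and
\[
S_n=\sum_{t<n}\phi(x_t),\qquad M_n=\max_{t<n}\phi(x_t),\qquad \tau_r=\min\{t\ge0:x_t\in B_r\}.
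\]
Suppose that $f$ mixes rapidly for an invariant probability with bounded positive density. Then, up to subpolynomial factors, these quantities grow like $n^{\max(1,\gamma)}$, $n^\gamma$ and $1/r$; see \cite{CN,Ga}.

Galatolo, Holland, Persson and Zhang \cite{GHPZ} showed that the exponents change when the invariant measure is infinite. They obtained logarithm laws for $\tau_r$ and $M_n$, and Borel--Cantelli estimates with a small loss in the exponents. Their approach needs a $\sigma$-finite invariant measure that is finite near the target, a strongly mixing first return map, and a return time whose tail has a power law. These hypotheses hold for intermittent maps. We ask what the laws are when no such structure is given.

\subsection{Smooth interval maps}
The question already arises in the quadratic family. A transitive quadratic map may have no absolutely continuous invariant probability \cite{Jo} and no asymptotic measure \cite{HK}. Martens \cite{Ma1} constructed a $\sigma$-finite invariant measure when the critical orbits lie in a closed invariant null set. He conjectured that some conservative quadratic maps have none. Al-Khal, Bruin and Jakobson \cite{ABJ} found maps whose $\sigma$-finite measure is infinite on every interval. For these maps the measure of a target says nothing about the time needed to reach it.

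\subsubsection{Known results on hitting times}
With an invariant probability, exponential limit laws were proved by Collet \cite{Co} under exponential tail estimates, and by Bruin and Todd \cite{BT} without them. Gupta, Nicol and Ott \cite{GNO} proved Borel--Cantelli lemmas for towers with integrable return time. In infinite measure, Rechberger and Zweim\"uller \cite{RZ} found limit laws under regular variation. All of these results concern targets of finite measure.

We show that one quantity governs extreme events for all such maps: the sum of $|Df^t(y)|^{-1}$ over the preimages $y$ of the target. It takes the place of the measure of the target and of the return time exponent.

\subsubsection{The method}
We cut the orbit into excursions between the times at which it reaches a fixed large scale. An excursion may follow a critical orbit for a very long time, and that orbit may be dense. We prove that, with overwhelming probability, an excursion meets only $r^{-o(1)}$ intervals of length $r$ centred at typical points. It follows that the parts of the critical orbits which excursions actually follow miss a typical target.

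We use several existing tools. Nice intervals are due to Martens \cite{Ma2}. The induced map is the canonical one of Przytycki and Rivera-Letelier \cite{PR}; see also \cite{RS}. Children of nice intervals and their geometric decay appear in \cite{BSS,KSS,LS}. The renewal estimates follow \cite{AD,Er}. The new ingredient is the count of the places visited by an excursion, made through successive generations of children.

\subsection{Outline of the paper}
The results are stated in Section~\ref{s:results}. Section~\ref{s:ind} constructs the induced map, and Section~\ref{s:lev} studies pull-backs when the critical orbits are dense. The main estimate, Theorem~\ref{t:avoid}, is proved in Section~\ref{s:avoid}. The statistical laws are deduced in Section~\ref{s:laws}. A distortion lemma is proved in the Appendix.

\section{Statement of main results}\label{s:results}

Lebesgue measure is denoted by $|\cdot|$, and ``a.e.'' refers to it. We write $u\asymp v$ if $u/v$ is bounded away from $0$ and $\infty$. Our standing assumptions are the following.
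\begin{enumerate}
\item[(A1)] $f\colon[0,1]\to[0,1]$ is $C^1$ and $f(\{0,1\})\subset\{0,1\}$. It has finitely many critical points $c$, all in $(0,1)$. Near each of them, $|f'(x)|\asymp|x-c|^{\ell_c-1}$ with $\ell_c>1$.
\item[(A2)] Away from the critical points, $f$ is $C^3$ and has negative Schwarzian derivative.
\item[(A3)] $X=f(X)$ is a finite union of compact intervals, and a.e.\ point of $X$ has an orbit dense in $X$.
\end{enumerate}
Sets as in (A3) are the metric attractors of smooth interval maps other than periodic orbits and Cantor sets \cite{SV}. For a target $\tx\in X$ define
\[
p_t=\frac1{|X|}\sum_{y\in X,\ f^t(y)=\tx}\frac1{|Df^t(y)|},\qquad A_n=\sum_{t<n}p_t,\qquad G_s=\sum_{t\ge0}e^{-st}p_t .
\]
We shall see that $A_n\to\infty$ and $A_n=O(n)$ for a.e.\ $\tx$. Up to bounded factors, $A_n$ does not depend on the typical target.

\subsection{Birkhoff sums, maxima and hitting times}

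\begin{thm}\label{t:growth}
For a.e.\ $\tx\in X$, every $\gamma>0$ and a.e.\ $x\in X$,
\[
\lim_{r\to0}\frac{\log A_{\tau_r}}{-\log r}=1,\qquad
\lim_{n\to\infty}\frac{\log M_n}{\log A_n}=\gamma,\qquad
\lim_{n\to\infty}\frac{\log S_n}{\log\max(n,A_n^\gamma)}=1 .
\]
\end{thm}

\begin{rmk}
If $A_n=n^{\beta+o(1)}$ with $\beta>0$, the exponents of $\tau_r$, $M_n$ and $S_n$ are $1/\beta$, $\gamma\beta$ and $\max(1,\gamma\beta)$. The first two have the form found in \cite{GHPZ} for intermittent maps. The theorem also describes the oscillations of all three quantities when $\log A_n/\log n$ has no limit.
\end{rmk}

\subsection{Dynamical Borel--Cantelli lemma}

\begin{thm}\label{t:BC}
For a.e.\ $\tx\in X$ and every non-increasing sequence $r_n>0$, the set
\[
\{x\in X: |x_n-\tx|<r_n\text{ for infinitely many }n\}
\]
is null if $\sum_nr_np_n<\infty$, and has full measure in $X$ if $\sum_nr_np_n=\infty$.
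\end{thm}

\subsection{Limit law for hitting times}

\begin{thm}\label{t:law}
For a.e.\ $\tx\in X$ and every absolutely continuous probability $m$ on $X$,
\[
\lim_{r\to0}\ \sup_{s>0}\ \Bigl|\int e^{-s\tau_r}\,dm-\frac{2rG_s}{1+2rG_s}\Bigr|=0 .
\]
\end{thm}

\begin{rmk}
If there is an invariant probability density $h$, then $sG_s\to h(\tx)$ as $s\to0$, and we recover the exponential law. If $G_s$ is regularly varying of index $-\beta$ at $0$, the limit law has Laplace transform $1/(1+s^\beta)$, as in \cite{RZ}. In general the theorem identifies the limit laws along all sequences of radii.
\end{rmk}

\subsection{Application: the quadratic family}
Lyubich \cite{Ly} proved that quadratic maps have no wild attractors. Hence we have the following.

\begin{cor}
Let $f(x)=ax(1-x)$ with $0<a\le4$. Unless $f$ has a periodic attractor or is infinitely renormalizable, a.e.\ orbit enters a set $X$ on which Theorems~\ref{t:growth}, \ref{t:BC} and \ref{t:law} hold.
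\end{cor}

In the two excluded cases a.e.\ orbit converges to a null set, so typical targets are not approached. We do not treat exceptional targets, and we do not determine which sequences $A_n$ occur.

\subsection{Typical targets and the critical orbits}
In Section~\ref{s:ind} we define an open interval $U\subset X$ and an induced map $F=f^R\colon U\to U$ with full branches. The \emph{excursion} of $x\in U$ is the sequence $x_0,\dots,x_{R(x)-1}$. A \emph{branch at $\tx$} is a pair $(y,t)$ with $y\in U$, $t<R(y)$ and $f^t(y)=\tx$. The three theorems rest on the following estimate.

\begin{thm}\label{t:avoid}
The time $R$ is finite a.e.\ in $U$. There are $c_0>0$ and sets $\cE_r\subset U$, with $|\cE_r|\le e^{-c_0(\log r)^2}$ for small $r$, such that the following holds for a.e.\ $\tx\in X$.
\begin{enumerate}
\item Let $r$ be small enough, depending on $\tx$. If $x\in U\setminus\cE_r$, $t<R(x)$ and $x_t\in B_r$, then $f^t$ maps a neighbourhood of $x$ diffeomorphically onto $B_r$.
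\item The sum of $|Df^t(y)|^{-1}$ over all branches at $\tx$ is finite.
\end{enumerate}
\end{thm}

\begin{rmk}
We derive (2) from (1). It says that the tower over $F$ projects to a $\sigma$-finite measure, which is assumed in \cite[Section~9]{GHPZ} and can fail for other towers \cite{BNT}. In particular, the maps conjectured in \cite{Ma1} do not exist. Item (2) does not bound the time spent in a ball, since the measure may be infinite on every interval. That control comes from item (1).
\end{rmk}

\section{The induced map}\label{s:ind}

\subsection{Pull-backs and distortion}
The map $f$ is piecewise monotone and transitive on $X$. So $X$ is a union of cyclically permuted intervals $X_1,\dots,X_q$, and $f^{qn}(J)=X_i$ for every interval $J\subset X_i$ and all large $n$ \cite[Chapter~2]{Ru}. Thus periodic points are dense in $X$, and so are the preimages of any point of $X$. Also $\inf_n|f^n(J)|>0$ for every interval $J\subset X$.

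Let $T$ be an open interval with closure in $(0,1)$. A \emph{pull-back} of $T$ by $f^n$ is a component $P$ of $f^{-n}(T)$. Its \emph{chain} is $P=P_0,P_1,\dots,P_n=T$, where $P_i$ is the component of $f^{i-n}(T)$ containing $f^i(P)$. An interval is \emph{critical} if it contains a critical point.

If none of $P_0,\dots,P_{n-1}$ is critical, then $f^n\colon P\to T$ is a diffeomorphism, and we call $P$ \emph{diffeomorphic}. In that case the Koebe principle \cite[Section~IV.1]{MS} applies: the logarithm of the absolute derivative of the inverse is Lipschitz on each $T'\Subset T$, with constant at most $C/\operatorname{dist}(T',\partial T)$.

The pull-backs of a short interval $T\subset X$ are uniformly short. Otherwise some fixed interval would have arbitrarily short iterates in $X$.

An \emph{end interval} of $T$ is a subinterval sharing an endpoint with $T$. For a measurable set $E$ put
\[
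\theta(E,T)=\sup\{|E\cap J|/|J| : J\text{ is an end interval of }T\}.
\]
This quantity is subadditive in $E$. If $J\subset T$ is an interval and $E\subset J$, then $\theta(E,T)\le\theta(E,J)\,\theta(J,T)$. The next lemma is proved in the Appendix.

\begin{lemma}\label{l:dist}
For each $d\ge0$ there is a non-decreasing function $\omega_d\colon[0,1)\to[0,1)$, with $\omega_d(\theta)\le C_d\theta^{\kappa_d}$ and $\kappa_d>0$, having the following property. Let $P$ be a pull-back of $T$ by $f^n$, with at most $d$ of $P_0,\dots,P_{n-1}$ critical. If $\theta(E,T)<1$, then $\theta(f^{-n}E,P)\le\omega_d(\theta(E,T))$.
\end{lemma}

Let $b$ be the number of critical points in $X$. The \emph{post-critical set} is the union of the orbits of their images. If it is not dense in $X$, its closure is null, by (A3).

\begin{lemma}\label{l:Y}
There is an open interval $Y\subset X$ with the following properties.
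\begin{enumerate}
\item[(Y1)] $f^n(\partial Y)\cap\overline Y=\emptyset$ for $n\ge1$. Each endpoint of $Y$ lands on a repelling periodic orbit on which no critical point lands.
\item[(Y2)] Every interval in $X$ contains a diffeomorphic pull-back of $Y$.
\item[(Y3)] A pull-back of $Y$ that meets $X$ contains at most one critical point, and that point lies in $X$.
\item[(Y4)] There is $\theta_0<1$ with $\theta(J,Y)\le\theta_0$ for every pull-back $J\subsetneq Y$ of $Y$.
\item[(Y5)] If the post-critical set is not dense in $X$, it misses $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take two periodic orbits in the interior of $X$ on which no critical point lands. They attract on neither side, so they are hyperbolic repelling by (A2). Let $z$ be a point of the first orbit. Choose a short interval $B\subset X$ away from both orbits, and so close to $z$ that the local inverse branch at $z$ contracts $B$ towards $z$. If the post-critical set is not dense, choose $B$ to miss it.

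Let $Z_1$ and $Z_2$ be the preimages of the two orbits under $f^n$. These sets are finite and forward invariant, and both meet $B$ when $n$ is large. Let $Y\subset B$ be bounded by two adjacent points of $Z_1\cup Z_2$, one from each set. Then (Y1), (Y3) and (Y5) hold. Diffeomorphic pull-backs of $Y$ accumulate on $z$, and hence on every preimage of $z$. This gives (Y2).

For (Y4), let $e\in\partial Y$, and let $f^m(e)$ have period $p$. For $y\in Y$ near $e$, define $y'$ near $e$ by $f^m(y')=f^{m+2p}(y)$. Then $y$ lies between $e$ and $y'$, and $|y'-e|\le C|y-e|$. If $y$ returns to $Y$, its first return time exceeds that of $y'$ by $2p$. By (Y1), each pull-back $J\subsetneq Y$ lies in an interval on which the first return time is constant. So $J$ cannot contain both $y$ and $y'$, and $|J|\le C\operatorname{dist}(J,\partial Y)$.
\end{proof}

\subsection{Pieces and good times}
A \emph{piece} of \emph{depth} $n$ is a pull-back of $Y$ by $f^n$ that meets $X$. Let $\cP$ be the set of all pieces. The notation $P_i$ always refers to the chain of $P$ down to $Y$. By (Y1), two pieces that meet are either equal, or the deeper one is compactly contained in the other.

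Fix a piece $U\subsetneq Y$ that is maximal with this property. A time $t\ge1$ is \emph{good} for $x\in U$ if $x_t\in U$ and the pull-back of $Y$ by $f^t$ containing $x$ is diffeomorphic. This pull-back then lies in $U$.

Let $R(x)$ be the first good time. Let $D(x)\subset\hat D(x)$ be the corresponding pull-backs of $U$ and $Y$. By the nesting of pieces, $R$ is constant on $D(x)$. The intervals $D(x)$ are the \emph{domains} of $F=f^R$. The good times are exactly the sums $T_j=R+R\circ F+\dots+R\circ F^{j-1}$, $j\ge1$. We put $T_0=0$.

A piece in $U$ is \emph{alive} if it is not contained in a domain of $F$. We record two facts.
\begin{enumerate}
\item[(P1)] If a piece $P\subset U$ contains $x$, and $P_s$ is critical for some $s<R(x)$, then $P$ is alive. Otherwise $\hat D(x)_s\supset P_s$ would be critical.
\item[(P2)] Let the interval $T$ lie in a piece at least as deep as $U$. A pull-back of $T$ by $f^t$ that meets $U\cap\{R>t\}$ is contained in this set. This follows by comparing depths. It applies to $T=B_r$ for a.e.\ $\tx$ and small $r$.
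\end{enumerate}

The inverse branches of $F^j$ extend diffeomorphically to $Y$. So they have uniformly Lipschitz distortion on $U$. By (Y4) and Lemma~\ref{l:dist}, the $j$-cylinders of $F$ have length at most $\lambda^j$ for some $\lambda<1$.

Once we know that $R<\infty$ a.e., it follows that $F$ is a Gibbs--Markov map. It then has an ergodic invariant probability $\nu=\rho\,dx$, with $\rho$ Lipschitz and bounded away from $0$. Its transfer operator $\cL$ with respect to $\nu$ has a spectral gap on Lipschitz functions \cite{Aa,AD}.

\section{Pull-backs when the critical orbits are dense}\label{s:lev}

In this section the post-critical set is dense in $X$.

\subsection{Levels and children}
A \emph{level} $\cQ$ consists of finitely many pieces, called \emph{roots}, together with all pieces that are pull-backs of them. We require each root to be maximal in $\cQ$ for inclusion. For example, $\cP$ is a level with the single root $Y$. Almost every point of $X$ lies in a maximal piece of $\cQ$.

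For $P\in\cQ$, let $n(P)$ be the last index $i$ with $P_i\in\cQ$. Thus $P_{n(P)}$ is a root. Since roots are maximal, for $P,P'\in\cQ$ we have
\begin{equation}\label{e:nest}
P'\subsetneq P\ \Longrightarrow\ n(P')>n(P),\text{ and }P'_i\text{ is not maximal for }i\le n(P).
\end{equation}
If $P_i$ is maximal and $i<n(P)$, then $P_{i+1}$ is maximal. So the maximal pieces among $P_0,\dots,P_{n(P)}$ form a final segment, which we call the \emph{tail} of $P$. The pieces of a tail are disjoint, so at most $b$ of them are critical.

The \emph{order} of $P$ is the number of critical pieces that precede its tail. We call $P$ \emph{free} if its order is $0$, and \emph{tame} if its order is at most $b$. Maximal pieces are free. Let $G(P)$ be the smallest free piece containing $P$. The \emph{rank} of $P$ is the number of tame pieces $Q$ with $P\subset Q\subsetneq G(P)$.

The pieces of order $1$ containing a critical point $c$ are its \emph{children}. We list them as $V^{c,1}\supsetneq V^{c,2}\supsetneq\cdots$. We write $V^{c,0}$ for the maximal piece containing $c$, if there is one. The definitions give the following.
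\begin{enumerate}
\item[(P3)] Let the piece $P$ be a pull-back by $f^t$ of a maximal piece $M$, and suppose it is not diffeomorphic. Then the last critical piece among $P_0,\dots,P_{t-1}$ is some $V^{c,j}$ with $j\ge0$, and $M$ belongs to its tail.
\end{enumerate}

Every level has infinitely many children. Indeed, the union of the maximal pieces is dense in $X$, and no piece has the periodic points of (Y1) in its closure. So there are infinitely many maximal pieces. Each of them meets the post-critical set, and so by (P3) lies in the tail of some $V^{c,j}$. Each tail is finite, and the claim follows.

We measure the geometry of a level by two numbers. The first is
\[
\eps(\cQ)=\sup\{\theta(P',P):P'\subsetneq P\text{ in }\cQ,\ P\text{ tame}\}.
\]
The second, $L(\cQ)\le1$, is the supremum of the total length of a tail. By (Y4) and Lemma~\ref{l:dist}, $\eps(\cP)\le\omega_{2b}(\theta_0)<1$.

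\begin{lemma}\label{l:rank}
If $P\in\cQ$ is a pull-back of $V^{c,j}$ with $j\ge1$, then its rank is at least $j$. Hence $\theta(P,G(P))\le\eps(\cQ)^j$.
\end{lemma}

\begin{proof}
Put $G=G(P)$. We first note the following.
\begin{itemize}
\item[($*$)] Let $Q\subset G$ and $Q\subset Q^*$ be pieces of $\cQ$, and let $Q_u$ be critical for some $u\le n(Q^*)$. Then $Q^*\subset G$.
\end{itemize}
Otherwise $G\subsetneq Q^*$. Then $G_u\supset Q_u$ is critical, and it is not maximal by \eqref{e:nest}. This is impossible, because $G$ is free.

For $1\le i\le j$, let $Q^i$ be the largest pull-back of $V^{c,i}$ with $P\subset Q^i\subset G$. It exists by ($*$), and $Q^i\neq G$ because $Q^i$ is not free. Replace $V^{c,i+1}$ by $V^{c,i}$ in the chain of $Q^{i+1}$. This gives a strictly larger piece, which lies in $G$ by ($*$). So $Q^i\supsetneq Q^{i+1}$.

It remains to show that $Q^i$ is tame. Let $Q^i_\sigma=V^{c,i}$. Suppose that $Q^i_u$ and $Q^i_v$ contain the same critical point, with $u<v\le\sigma$. Then $Q^i_u\subsetneq Q^i_v$. Pulling back $Q^i_v$ by $f^u$ gives a pull-back of $V^{c,i}$ strictly containing $Q^i$. It lies in $G$ by ($*$), contrary to the choice of $Q^i$. So the order of $Q^i$ is at most $b$.
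\end{proof}

\begin{lemma}\label{l:half}
There is $\eps_*\in(0,\frac12)$ with the following property. If $\eps(\cQ)\le\eps_*$ and $P\in\cQ$ is tame, then the pieces $Q\subsetneq P$ of $\cQ$ with $G(Q)\supset P$ cover at most half of $P$.
\end{lemma}

\begin{proof}
Put $n=n(P)$. It suffices to consider pieces $Q$ that are maximal among those properly contained in $P$. Such a $Q$ is not free.

For $n<i\le n(Q)$, the piece $Q_i$ is maximal. Otherwise, pulling back a larger piece gives $Q'\supsetneq Q$ with $n(Q')\ge i>n$. Then $Q'\subsetneq P$ by \eqref{e:nest}, contrary to the choice of $Q$.

So $Q_i$ contains a critical point $c$ for some $i\le n$. Then $c\in P_i$ and $f^{n-i}(c)\in Q_n$. At most $2b$ of $P_0,\dots,P_n$ are critical, so there are at most $2b$ such points $f^{n-i}(c)$. Thus all the $Q_n$ lie in a union $E$ of at most $2b$ pieces properly contained in $P_n$. We have $\theta(E,P_n)\le2b\eps_*$. Choose $\eps_*$ so that $2b\eps_*<1$ and $\omega_{2b}(2b\eps_*)\le\frac12$, and apply Lemma~\ref{l:dist}.
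\end{proof}

\subsection{Passing to a deeper level}
Fix $m\ge1$. Let $Z$ be the set of those children $V^{c,m}$ that exist; it is not empty. Discard each member of $Z$ that is properly contained in a pull-back of a member of $Z$. The remaining members are the roots of a level $\Gamma_m\cQ\subset\cQ$. It has the following properties.
\begin{enumerate}
\item[(P4)] Every $V^{c,j}$ with $j\ge m$ lies in a piece of $\Gamma_m\cQ$. No piece of $\Gamma_m\cQ$ is maximal in $\cQ$. The free pieces of $\Gamma_m\cQ$ are tame in $\cQ$.
\end{enumerate}
The first claim follows by induction on the depth of the members of $Z$. The other two hold because the roots are children, and a tail has at most $b$ critical pieces.

\begin{lemma}\label{l:step}
There are $C,\kappa>0$ such that, for every level $\cQ$ with $\eps=\eps(\cQ)<1$,
\[
\eps(\Gamma_m\cQ)\le C\eps^{\kappa m}.
\]
If $\eps\le\frac12$, then also $L(\Gamma_m\cQ)\le\bigl(b(m-1)+2\eps\bigr)L(\cQ)$.
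\end{lemma}

\begin{proof}
Put $\cQ'=\Gamma_m\cQ$, and write $n'$ for the function $n$ of $\cQ'$. Let $P'\subsetneq P$ in $\cQ'$, with $P$ tame in $\cQ'$. Put $v=\min(n'(P'),n(P))$.

We claim that $P_v$ is maximal in $\cQ$. This is clear if $v=n(P)$. Otherwise $P_v$ contains the child $P'_v$, so it is critical. It comes after the child $P_{n'(P)}$ in the chain of $P$, so it is maximal.

The piece $P'_v$ is a pull-back of some $V^{c,m}$. So $\theta(P'_v,P_v)\le\eps^m$ by Lemma~\ref{l:rank}. At most $3b$ of $P_0,\dots,P_v$ are critical, and Lemma~\ref{l:dist} gives the first bound.

Now let $I_0,I_1,\dots$ be a tail of $\cQ'$. Let $M^t\supsetneq I_t$ be maximal in $\cQ$, and let $P^t\supsetneq I_0$ be its pull-back by $f^t$. Then $P^{t+1}\subset P^t$.

Suppose that $P^t$ is not free in $\cQ$. The last critical piece before its tail is a child $V=P^t_s$, and $M^t$ is in the tail of $V$. Since $V\supsetneq I_s$ and $I_s$ is maximal in $\cQ'$, (P4) shows that $V=V^{c,j}$ with $j<m$. The corresponding $I_t$ are disjoint, so their total length is at most $b(m-1)L(\cQ)$.

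List the distinct free pieces among the $P^t$ as $H^1\subsetneq H^2\subsetneq\cdots$. If $P^t=H^i$, then
\[
I_t\subsetneq H^1_t\subsetneq\dots\subsetneq H^i_t=M^t,
\]
and each $H^l_t$ is free. So $|I_t|\le\eps^i|M^t|$. For fixed $i$, these $M^t$ belong to the tail of $H^i$. Summing over $i$ gives at most $2\eps L(\cQ)$.
\end{proof}

We now fix a sequence of levels. Choose $m$ so large that $\cQ_0=\Gamma_m\cP$ has $\eps(\cQ_0)\le\eps_*$, and all its pieces are at least as deep as $U$. Put
\[
\cQ_{k+1}=\Gamma_{m_k}\cQ_k,\qquad m_k=\begin{cases}N2^k,&k\text{ even},\\1,&k\text{ odd}.\end{cases}
\]
For even $k$ let $\eta_k=C\eps_*^{\kappa m_k}$. Choose the integer $N$ so large that
\[
\eta_k\le\eps_*,\qquad C\eta_k^\kappa\le\eps_*,\qquad 16bm_k\eta_k\le1
\]
for all even $k$. By Lemma~\ref{l:step}, $\eps(\cQ_k)\le\eps_*$ for all $k$. For even $k$ the same lemma gives
\[
L(\cQ_{k+1})\le bm_kL(\cQ_k),\qquad L(\cQ_{k+2})\le2\eta_kL(\cQ_{k+1})\le L(\cQ_k)/8 .
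\]
Let $O_k$ be the union of the tails of the pieces $V^{c,j}$ of $\cQ_k$ with $0\le j<m_k$. Then
\begin{equation}\label{e:O}
\sum_k|O_k|\le\sum_kbm_kL(\cQ_k)<\infty .
\end{equation}
By Lemma~\ref{l:rank}, the pieces of $\cQ_{k+1}$ have length at most $2^{-m_k}$. So we can choose $k(r)=O(\log\log(1/r))$ such that all pieces of $\cQ_{k(r)}$ are shorter than $r$.

\section{Proof of Theorem~\ref{t:avoid}}\label{s:avoid}

Suppose first that the post-critical set is not dense. By (Y5), $F$ is the first return map to $U$. Item (1) holds with $\cE_r=\emptyset$ for every $\tx$ outside the closure of the post-critical set. The invariant measure $\sum_tf^t_*(\nu|_{\{R>t\}})$ has a density $h$, which is comparable to the sum in item (2). We have $h=\rho$ on $U$, and $h(x)\le|f'(x)|h(f(x))$ a.e. Since a.e.\ orbit enters $U$, item (2) follows.

From now on the post-critical set is dense. Every piece of $\cQ_k$ that meets $U$ is contained in $U$, and all roots of $\cQ_k$ are critical.

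\subsection{The complexity of an excursion}

\begin{lemma}\label{l:mark}
There are $\delta>0$ and $m$ with the following property. In every free piece $P\subset U$ of $\cQ_0$, a proportion at least $\delta$ of the points belongs to at most $m$ alive pieces contained in $P$.
\end{lemma}

\begin{proof}
Let $t$ be the first index for which $P_t$ is critical. Then $f^t$ maps $P$ diffeomorphically onto $M=P_t\subset X$. This is one of the finitely many critical maximal pieces.

By (Y1), an iterate of $f$ maps a neighbourhood of each $e\in\partial M$ diffeomorphically onto a neighbourhood of a repelling periodic point. By (Y2), choose a diffeomorphic pull-back of $Y$ very near that point, on the side corresponding to $M$. Pull it back repeatedly along the periodic orbit, and then to $e$. This gives diffeomorphic pull-backs of $Y$ in $M$, which contain pull-backs $W^1,W^2,\dots$ of $U$.

The lengths of the $W^i$ and their distances to $e$ are comparable to one geometric sequence. Hence the union $W$ of these intervals, taken over both endpoints of $M$, satisfies $\theta(M\setminus W,M)<1$. By Lemma~\ref{l:dist}, $f^{-t}(W)$ occupies a definite proportion of $P$.

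The periodic orbit avoids $\overline Y$. So each $W^i$ is contained in at most $m$ pieces, with $m$ independent of $i$. The pull-back $W'\subset P$ of $W^i$ has a good time, so it lies in a domain of $F$. An alive piece that meets $W'$ therefore contains $W'$. At most $m$ such pieces lie in $P$.
\end{proof}

Let $n_k(x)$ be the number of alive free pieces of $\cQ_k$ containing $x\in U$, and put $\Phi_k=\int_Un_k\,dx$. Iterating Lemma~\ref{l:mark} gives $|\{n_0>j\}|\le Ce^{-c_1j}$ with $c_1>0$. In particular $\Phi_0<\infty$.

A tame piece of rank $j+1$ lies in a tame piece of rank $j$ with the same $G$, and it is among the pieces counted in Lemma~\ref{l:half}. Hence, at any level $\cQ_k$:
\begin{enumerate}
\item[(P5)] The tame pieces $Q$ of rank $j$ with $G(Q)=G$ cover at most $2^{-j}|G|$.
\end{enumerate}

We can now show that $R<\infty$ a.e. Let $x\in U$ have a dense orbit, and suppose there is a smallest free piece $G$ of $\cQ_0$ containing $x$. The orbit of $x$ enters every child at arbitrarily late times. So by Lemma~\ref{l:rank}, $x$ lies in tame pieces $Q$ of every rank with $G(Q)=G$. By (P5), such points form a null set. Thus a.e.\ $x$ lies in infinitely many free pieces. Only finitely many of them are alive, so $x$ lies in a domain of $F$.

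A piece in $U$ that contains an alive piece is alive. So by (P5), the alive tame pieces of $\cQ_k$ of rank $j$ have total length at most $2^{-j}\Phi_k$. By (P4), this gives $\Phi_{k+1}\le2\Phi_k$.

Define the \emph{complexity} $\chi_k(x)$ as the maximum of $2$, of $n_0(x)$, and of the ranks of the alive pieces of $\cQ_0,\dots,\cQ_k$ containing $x$. We have shown that, for some $c_1>0$,
\begin{equation}\label{e:chi}
|\{\chi_k>j\}|\le C2^ke^{-c_1j}.
\end{equation}

\subsection{The places visited by an excursion}
Fix $k_0$ and a maximal piece $M_*$ of $\cQ_{k_0}$, and put
\[
K=(M_*\cap X)\setminus\bigcup_{k\ge k_0}O_k .
\]
By \eqref{e:O}, countably many such sets cover a.e.\ point of $X$. It therefore suffices to treat $\tx\in K$.

For $i>k_0$, call a maximal piece of $\cQ_i$ \emph{relevant} if the maximal piece of $\cQ_{i-1}$ containing it meets $K$.

\begin{lemma}\label{l:count}
Let $x\in U$ have a dense orbit and $R(x)<\infty$. Let $k>k_0$ and $\chi=\chi_k(x)$.
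\begin{enumerate}
\item The excursion of $x$ visits a given maximal piece of $\cQ_k$ along a diffeomorphic pull-back at most $\chi^{Ck}$ times.
\item It visits at most $\chi^{Ck^2}$ relevant pieces of the levels $\cQ_{k_0+1},\dots,\cQ_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i\le k$. At most $(\chi+1)n_i(x)$ alive tame pieces of $\cQ_i$ contain $x$, since those with the same $G$ have different ranks. By (P4), this number also bounds $n_{i+1}(x)$. By induction it is at most $(\chi+1)^{i+2}$.

Consider the pieces $P\ni x$ that are pull-backs of maximal pieces of $\cQ_i$ by $f^t$, for some $t<R(x)$. All but at most one of them are alive. Indeed, if $P$ is not alive, then $n(P)\ge R(x)$ by (P1). By \eqref{e:nest}, no smaller piece is then of this form. Thus
\begin{equation}\label{e:tame}
\text{at most }(\chi+1)^{i+2}+1\text{ of these pieces are tame.}
\end{equation}
A diffeomorphic pull-back of a given maximal piece is free, and its depth determines $t$. This proves (1).

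For (2), let $k_0\le i<k$, and let $M$ be a maximal piece of $\cQ_i$ that meets $K$. We count the maximal pieces $I\subset M$ of $\cQ_{i+1}$ visited by the excursion.

Let $t=t(I)$ be the time of the first visit to $I$. Let $P^I\ni x$ be the pull-back of $I$ by $f^t$. Suppose that $P^I_u$ and $P^I_v$ contain the same critical point, with $u<v\le t$. Then $x_u\in P^I_v$, so the orbit visits $I$ at the earlier time $u+t-v$, which is impossible. Hence $P^I$ is tame in $\cQ_{i+1}$.

Now pull back $M$ along $x_0,\dots,x_t$. By \eqref{e:tame}, the number of $I$ for which this pull-back is diffeomorphic is at most $(\chi+1)^{i+2}+1$.

For any other $I$, (P3) gives a last critical piece $V=V^{c,j}$, at a time $s<t$. Since $M$ meets $K$, we have $j\ge m_i$. By (P1) and Lemma~\ref{l:rank}, we have $j\le\chi$. So there are at most $b\chi$ choices of $V$. The piece $V$ determines $t-s$, which is the difference between the depths of $V$ and $M$.

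We claim that, for fixed $V$, the map $I\mapsto P^I$ is injective. Let $I$ and $I'$ have times $s<t$ and $s'<t'$, with $t<t'$. If $s'<t$, then $V_{s'-s}$ meets $V$ at $x_{s'}$. It then contains $V$ and is critical, contrary to the choice of $s$. So $s'\ge t$. By (P4), $V$ lies in a piece of $\cQ_{i+1}$. The pull-back of that piece along $x_t,\dots,x_{s'}$ lies in the maximal piece $I$. Hence the pull-back of $V$ along $x_0,\dots,x_{s'}$ lies in $P^I$. It strictly contains $P^{I'}$, because $I'\subsetneq M$. This proves the claim.

By \eqref{e:tame} at level $i+1$, at most $\chi^{C(i+1)}$ pieces $I\subset M$ are visited. At level $k_0$ only $M_*$ meets $K$. At deeper levels, each maximal piece that meets $K$ is relevant. Multiplying over $i$ proves (2).
\end{proof}

Let $k=k(r)>k_0$, and let $z\in K$ be within $2r$ of a point $x_t$ of the excursion. We claim that $z$ is within $2r$ of an endpoint of $M_*$, or of an endpoint of a piece counted in Lemma~\ref{l:count}(2).

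This is clear if $x_t\notin M_*$. Otherwise follow the maximal pieces containing $x_t$ through the levels $k_0,\dots,k$. If one of them omits $z$, the first such piece is relevant, and it has an endpoint between $z$ and $x_t$. If none omits $z$, the last one is relevant and shorter than $r$. This proves the claim. Hence
\begin{equation}\label{e:cover}
\bigl|\{z\in K:\ |z-x_t|\le2r\text{ for some }t<R(x)\}\bigr|\le Cr\,\chi_{k}(x)^{Ck^2}.
\end{equation}

\subsection{Proof of item (1)}
For dyadic $r$, let $\cE'_r$ be the set of $x\in U$ with $\chi_{k(r)}(x)>(\log r)^2$. Add to it the null set of points that have no dense orbit or have $R=\infty$. For $x\notin\cE'_r$, the right side of \eqref{e:cover} is at most $r^{1/2}$ when $r$ is small.

Let $\Lambda_r$ be the set of points $f^i(c)$, with $c\in X$ critical and $i\ge1$, for which there are $x\in U\setminus\cE'_r$ and $s\ge0$ such that
\[
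s+i<R(x)\qquad\text{and}\qquad|f^i([c,x_s])|\le r .
\]
Here $[c,x_s]$ is the closed interval between the two points.

Take finitely many points of $\Lambda_r$ that arise from the same $c$, with $x_s$ on the same side of $c$. Among the corresponding points $x_s$, let $x^*_{s^*}$ be the closest to $c$. Then $|f^i([c,x^*_{s^*}])|\le r$ for each of the corresponding $i$.

We also have $s^*+i<R(x^*)$ when $r$ is small. Indeed, $\hat D(x^*)_{s^*}$ does not contain $c$. So the image of $[c,x^*_{s^*}]$ under $f^{R(x^*)-s^*}$ covers the interior of a component of $Y\setminus U$. The lengths of all later images are therefore bounded below by a constant.

Thus all the chosen points of $\Lambda_r$ lie within $r$ of the single excursion of $x^*$. The set $\Lambda_r$ is countable, so \eqref{e:cover} gives
\[
|\{z\in K:\operatorname{dist}(z,\Lambda_r)<r\}|\le2b\,r^{1/2}.
\]
By the Borel--Cantelli lemma, a.e.\ $\tx\in K$ satisfies $\operatorname{dist}(\tx,\Lambda_r)\ge r$ for all small dyadic $r$.

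For any small $r'$, take a dyadic $r\in[2r',4r')$ and put $\cE_{r'}=\cE'_r$. The bound on $|\cE_{r'}|$ follows from \eqref{e:chi}. Let $x\notin\cE_{r'}$, $t<R(x)$ and $x_t\in B_{r'}$. Suppose that the pull-back of $B_{r'}$ along the orbit contains a critical point $c$ at a time $s<t$. Pull-backs of $B_{r'}$ are short, so $c\in X$. Also $f^{t-s}([c,x_s])\subset B_{r'}$. Hence $f^{t-s}(c)\in\Lambda_r\cap B_{r'}$, a contradiction. This proves item (1).

\subsection{Proof of item (2)}
Let $\tx$ be a density point of $K$ outside the post-critical set, for which item (1) and (P2) hold. Every branch at $\tx$ extends diffeomorphically over some $B_r$.

Fix a small dyadic $r$, and put $k=k(r/2)$. Let $(y,t)$ be a branch that extends over $B_r$, and let $P\ni y$ be the pull-back of $B_{r/2}$. By (P2), $P\subset U\cap\{R>t\}$. By the Koebe principle,
\[
|Df^t(y)|^{-1}\le Cr^{-1}|P\cap f^{-t}(K)| .
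\]
For a.e.\ $x\in P\cap f^{-t}(K)$, the maximal piece of $\cQ_k$ containing $x_t$ is relevant and lies in $B_r$. So it is visited along a diffeomorphic pull-back. By Lemma~\ref{l:count}, a given $x$ occurs in this way for at most $\chi_k(x)^{Ck^2}$ branches.

By \eqref{e:chi}, the $L^2$ norm of $\chi_k^{Ck^2}$ is finite and equal to $r^{-o(1)}$. So the branches that extend over $B_r$ have a finite sum.

If the branch does not extend over $B_{2r}$, then $P\subset\cE_{2r}$ by item (1). By the Cauchy--Schwarz inequality, these branches contribute at most $r^{-1-o(1)}|\cE_{2r}|^{1/2}$. This is summable over dyadic $r$, and item (2) follows.\qed

\section{Proofs of Theorems~\ref{t:growth}, \ref{t:BC} and \ref{t:law}}\label{s:laws}

Almost every point of $X$ enters $U$, the map $F$ is ergodic, and the iterates of $U$ cover $X$. So $f$ is conservative and ergodic on $X$.

The conclusions of Theorems~\ref{t:growth} and \ref{t:BC} are unaffected by dropping a finite part of the orbit. In their proofs we may therefore start in $U$ with distribution $\nu$.

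Give a branch $(y,t)$ at $\tx$ the \emph{weight} $w(y,t)=\rho(y)/|Df^t(y)|$. Let $h$ be the sum of all the weights. By Theorem~\ref{t:avoid}, $0<h<\infty$ for a.e.\ $\tx$.

Let $P_{y,t}(r)\ni y$ be the pull-back of $B_r$. Call the branch \emph{$r$-regular} if it extends diffeomorphically over $B_{2r}$. Theorem~\ref{t:avoid}, (P2) and the Koebe principle give the following for small $r$.
\begin{enumerate}
\item[(P6)] Every visit to $B_r$ by an excursion starting outside $\cE_{2r}$ is made along an $r$-regular branch. For such a branch, $f^t_*(\nu|_{P_{y,t}(r)})$ has density at most $Cw(y,t)$.
\end{enumerate}
In particular, an excursion meets $B_r$ with probability $O(r)$.

\subsection{Renewal estimates}
Let $N_n=\#\{j\ge0:T_j<n\}$ and $a_n=\int N_n\,d\nu$. Put $u_n=a_{n+1}-a_n\in[0,1]$, and note that $a_n\to\infty$. For $s>0$ let
\[
\cL_sv=\cL(e^{-sR}v),\qquad\psi(s)=\int(1-e^{-sR})\,d\nu .
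\]

\begin{lemma}\label{l:ren}\leavevmode
\begin{enumerate}
\item $\log N_n/\log a_n\to1$ a.e.
\item As $s\to0$, we have $\psi(s)\sum_{j\ge0}\cL_s^jv=\int v\,d\nu+o(1)\|v\|_{\mathrm{Lip}}$, uniformly on $U$ and in $v$.
\item For a.e.\ $\tx$, we have $A_n\asymp a_n$, and $\psi(s)G_s\to h$ as $s\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $e_n=\int\min(R,n)\,d\nu$. We have $\sum_{j<N_n}\min(R\circ F^j,n)\le2n$, and $\{N_n>j\}$ is a union of $j$-cylinders. Bounded distortion therefore gives $a_ne_n\le Cn$. By Markov's inequality,
\[
\nu(N_n\le j)\le je_n/n\le Cj/a_n,\qquad\nu(N_n\ge j)\le a_n/j .
\]
Apply the Borel--Cantelli lemma along the first times at which $a_n\ge2^i$, and use monotonicity.

(2) For each domain $D$ of $F$ we have $\|\cL(1_Dv)\|_{\mathrm{Lip}}\le C\nu(D)\|v\|_{\mathrm{Lip}}$. Hence $\|\cL_s-\cL\|\le C\psi(s)$. So the leading eigenvalue of $\cL_s$ is $1-\psi(s)+O(\psi(s)^2)$, its spectral projection tends to that of $\cL$, and the spectral gap persists. Summing the geometric series proves (2).

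(3) Let $q_t$ be the density of $f^t_*\nu$ at $\tx$. Splitting orbits at their last good time gives
\begin{align*}
\sum_{t<n}q_t&=\sum_{(y,t)}w(y,t)\sum_j\cL^j1_{\{T_j<n-t\}}(y),\\
\sum_te^{-st}q_t&=\sum_{(y,t)}w(y,t)\,e^{-st}\sum_j\cL_s^j1(y).
\end{align*}
By bounded distortion, the first inner sum is comparable to $a_{n-t}$. Since $h<\infty$, we get $\sum_{t<n}q_t\asymp a_n$. By (2) and dominated convergence, $\psi(s)\sum_te^{-st}q_t\to h$. The Chacon--Ornstein theorem \cite[Section~2.2]{Aa} gives $A_n/\sum_{t<n}q_t\to1$ for a.e.\ $\tx$. Abel summation completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:growth}}
Let $\sigma_r$ be the index of the first excursion that meets $B_r$. By (P6), $\nu(\sigma_r<j)\le Cjr$. The Borel--Cantelli lemma along dyadic $r$ gives $\sigma_r\ge r^{-1+o(1)}$ a.e.

Fix a branch $(y,t)$ at $\tx$. The map $F$ has exponential decay of correlations for Lipschitz observables, and $\nu$ has local dimension $1$ at $y$. By Galatolo's logarithm law \cite{Ga}, a.e.\ $F$-orbit comes within distance $r$ of $y$ after $r^{-1+o(1)}$ steps. As $f^t$ is Lipschitz, we conclude that $\sigma_r=r^{-1+o(1)}$.

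It follows that $N_{\tau_r}=r^{-1+o(1)}$ and $\min_{t<n}|x_t-\tx|=N_n^{-1+o(1)}$. Lemma~\ref{l:ren} now gives the first two limits. Since $S_n\ge\max(n,M_n)$, it also gives the lower bound in the third.

For the upper bound, fix $\epsilon>0$, and fix $\alpha\in(0,1]$ with $\alpha\gamma<1$. Let $j$ run through the powers of $2$, and put $r=j^{-\epsilon}$. Then $\sum_jj\,\nu(\cE_{2r})<\infty$. So almost surely, for large $j$, none of the first $j$ excursions starts in $\cE_{2r}$.

By (P6), the sum of $\phi^\alpha$ over the $r$-regular visits to $B_r$ in one excursion has expectation at most $Ch\int\phi^\alpha\,dx$. Use Markov's inequality and the Borel--Cantelli lemma. Almost surely, for large $j$, the sum of $\phi^\alpha$ over the visits to $B_r$ in the first $j$ excursions is at most $j^{1+\epsilon}$.

Outside $B_r$ we have $\phi\le j^{\epsilon\gamma}$. Take $N_n\le j<2N_n$, and use $(\sum\phi)^\alpha\le\sum\phi^\alpha$. This gives
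\[
S_n\le n(2N_n)^{\epsilon\gamma}+(2N_n)^{(1+\epsilon)/\alpha}.
\]
Let $\epsilon\to0$ and $\alpha\to\min(1,1/\gamma)$. Since $N_n\le n$ and $N_n=A_n^{1+o(1)}$, the upper bound follows.\qed

\subsection{Proof of Theorem~\ref{t:BC}}
By Lemma~\ref{l:ren}(3) and Abel summation, $\sum r_np_n$ and $\sum r_nu_n$ converge or diverge together. Shifting $(r_n)$ by a fixed number of places does not change this.

Suppose that the series converge. Given the $j$-cylinder of $x$, the $j$th excursion meets $B_{r_{T_j}}$ with probability at most $Cr_{T_j}$, by (P6) and bounded distortion. These probabilities have total expectation at most $C\sum r_nu_n$. So only finitely many excursions contain a hit.

Suppose that the series diverge. Fix a branch $(y,t_0)$ at $\tx$, and put $\delta_n=c\min(1,r_{n+t_0})$ with $c>0$ small. For a cylinder $Z$ of $F$ of length $j\ge0$, let $t(Z)$ be the value of $T_j$ on $Z$, and put
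\[
E_Z=\{x\in Z:|F^j(x)-y|<\delta_{t(Z)}\}.
\]
If $x\in E_Z$, then $|x_n-\tx|<r_n$ for $n=t(Z)+t_0$. It suffices to show that a.e.\ $x$ lies in infinitely many $E_Z$.

We have $\nu(E_Z)\asymp\nu(Z)\delta_{t(Z)}$. So $\xi_n=\sum_{t(Z)<n}1_{E_Z}$ has mean comparable to $\Sigma_n=\sum_{t<n}u_t\delta_t$, which tends to infinity.

Fix $Z$, and consider the cylinders $Z'\subsetneq Z$ with $t(Z')<n$. For each $i\ge1$, at most two cylinders that are $i$ symbols longer than $Z$ meet the interval $E_Z$ without lying in it. Their sets $E_{Z'}$ have measure at most $C\lambda^i\nu(E_Z)$.

The cylinders contained in $E_Z$ lie in disjoint maximal ones $Z_0$. Since $(\delta_n)$ is non-increasing, bounded distortion gives
\[
\sum_{Z'\subset Z_0,\ t(Z')<n}\nu(E_{Z'})\le C\nu(Z_0)\Sigma_n .
\]
Hence $\int\xi_n^2\,d\nu\le C(\Sigma_n+\Sigma_n^2)$.

By the Paley--Zygmund inequality, the set of points lying in infinitely many $E_Z$ has measure at least some $\delta>0$ that does not depend on the sequence. Apply this to the shifted sequences. The set then has a definite proportion in every cylinder. By L\'evy's zero--one law it has full measure.\qed

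\subsection{Proof of Theorem~\ref{t:law}}
Fix $\Theta>1$, and first let $r\to0$ with $r/\Theta\le\psi(s)\le\Theta r$. Constants may depend on $\Theta$ and $\tx$. By Lemma~\ref{l:ren}(2), the function $W=\sum_j\cL_s^j1$ is $O(1/r)$.

Fix $\epsilon>0$, and choose finitely many branches of total weight at least $h-\epsilon$. Choose $l=O(\log(1/r))$ with $\lambda^l\le r^2$. Let $H$ be the union of the $l$-cylinders contained in the corresponding intervals $P_{y,t}(r)$.

We may assume that $\tx$ is not periodic. Then these intervals are disjoint for small $r$, so $\nu(H)=2r(h+O(\epsilon))$. By (P6), the set $H'$ of points outside $H$ whose excursion meets $B_r$ has measure $O(\epsilon r)$. We claim that, for a.e.\ $\tx$,
\begin{equation}\label{e:short}
\sum_{0<i<l}\nu(H\cap F^{-i}H)=o(r),\qquad\int_H(1-e^{-sT_l})\,d\nu=o(r).
\end{equation}

The $i$-cylinders meeting $H$ have total measure $O(r+\lambda^i)$. So $\nu(H\cap F^{-i}H)=O(r(r+\lambda^i))$. For fixed $i$ this intersection is empty when $r$ is small. Otherwise $F^i$ would map one chosen point $y$ to another or to itself, and $\tx$ would be periodic. This proves the first estimate.

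For the second, note that $\int(1-e^{-sT_l})\,d\nu\le l\psi(s)$. Thus, for fixed $C$, the function
\[
y\mapsto\frac1r\int_{U\cap(y-Cr,\,y+Cr)}(1-e^{-sT_l})\,d\nu
\]
has integral $O(r\log(1/r))$. This is summable over dyadic $r$, with the largest allowed $s$ and $l$ at each scale. So the function tends to $0$ for a.e.\ $y$. In particular it does so at every preimage of a.e.\ $\tx$. This proves \eqref{e:short}.

Let $\sigma$ be the first $j\ge0$ with $F^j(x)\in H$, and put $E=\int e^{-sT_\sigma}\,d\nu$. Splitting according to $\sigma$ gives
\begin{equation}\label{e:first}
\int_HW\,d\nu=\sum_{i\ge0}\sum_{j\ge0}\int_H\cL_s^{j+i}1_{\{\sigma=j\}}\,d\nu .
\end{equation}
By Lemma~\ref{l:ren}(2), the left side is $\nu(H)/\psi(s)+o(1)$. On the right, the terms with $i=0$ sum to $E$. The terms with $0<i<l$ sum to $o(1)$, by \eqref{e:short} and the bound on $W$.

For the remaining terms put $v=\sum_j\cL_s^{j+l}1_{\{\sigma=j\}}$. The set $\{\sigma=j\}$ is a union of $(j+l)$-cylinders, so $\|v\|_{\mathrm{Lip}}\le C\int v\,d\nu$. By \eqref{e:short} and the bound on $W$, we have $\int v\,d\nu=E+o(1)$. So by Lemma~\ref{l:ren}(2), these terms sum to $E\,\nu(H)/\psi(s)+o(1)$.

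Solving \eqref{e:first} for $E$ gives
\[
E=\frac{\nu(H)}{\nu(H)+\psi(s)}+o(1).
\]
We have $\tau_r\le T_\sigma+O(1)$. Also $\tau_r\ge T_\sigma$, unless an earlier excursion starts in $H'$. That event contributes at most $\int_{H'}W\,d\nu=O(\epsilon)$ to $\int e^{-s\tau_r}d\nu$. Let $\epsilon\to0$ and use Lemma~\ref{l:ren}(3). We obtain
\[
\int e^{-s\tau_r}\,d\nu=\frac{2rG_s}{1+2rG_s}+o(1).
\]

We may replace $\nu$ by any absolutely continuous probability $m$, by the argument of \cite{Zw}. The bounded functions $g=e^{-s\tau_r}$ satisfy $g\circ f-g\to0$ in measure. By ergodicity, the densities of the signed measures $m'-f_*m'$, with $m'$ absolutely continuous, are dense among the $L^1$ functions of mean zero. Hence $\int g\,d(m-\nu)\to0$.

Finally, both expressions in the theorem decrease in $s$ and take values in $[0,1]$. At the two ends of our range of $s$, the second is within $O(1/\Theta)$ of $1$ and of $0$, with a constant depending only on $h$. Letting $\Theta\to\infty$ gives the supremum over all $s>0$.\qed

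\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{l:dist}]
The chain splits into at most $d+1$ diffeomorphic blocks and at most $d$ single critical steps. It suffices to treat each kind. Put $\theta=\theta(E,T)$.

Consider a diffeomorphism $f^n\colon P\to T$, and normalize $T=(0,1)$. For $0<\zeta\le\frac12$, divide $T$ into the cells $[\zeta^{i+1}/2,\zeta^i/2]$, $i\ge0$, and their mirror images. By the Koebe principle, the inverse map has distortion at most $C(\zeta)$ on the union of two adjacent cells. An end interval of $P$ consists of preimages of whole cells and part of one more. This last preimage has length comparable to that of its neighbour.

For $\zeta=\frac12$, the set $E$ occupies a proportion at most $2\theta$ of each cell. Hence $\theta(f^{-n}E,P)\le C\theta$. For $\zeta=(1-\theta)/2$, the complement of $E$ occupies a proportion at least $\zeta$ of each cell. Hence $\theta(f^{-n}E,P)$ is bounded away from $1$ in terms of $\theta$.

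Now consider one critical step, and put $\ell=\max_c\ell_c$. By (A1), every interval $J$ satisfies
\[
\frac{|J\cap f^{-1}E|}{|J|}\le C\Bigl(\frac{|f(J)\cap E|}{|f(J)|}\Bigr)^{1/\ell},\qquad\sup_J|f'|\le C\frac{|f(J)|}{|J|}.
\]
If $J$ is an end interval of $P$, then $f(J)$ is an end interval of $T$. The first inequality gives $\theta(f^{-1}E,P)\le C\theta^{1/\ell}$. The second gives $1-\theta(f^{-1}E,P)\ge(1-\theta)/C$.
\end{proof}

\end{document}
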